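\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\TT{{\mathbb T}}
\def\VV{{\mathbb V}}
\def\A{{\mathcal A}}
\def\HH{{\mathcal H}}
\def\X{{\mathcal X}}
\def\I{{\mathcal I}}
\def\p{\partial}
\def\T{\Theta}
\def\ee{{\mathbf e}}
\def\tn{\theta_{\rm null}}
\def\Sing{\operatorname{Sing}}
\def\codim{\operatorname{codim}}
\def\im{\operatorname{Im}}
\def\sys{\operatorname{sys}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Multiplicity loci of the universal theta divisor]{The dimensions of all the multiplicity loci of the universal theta divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
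\begin{abstract}
We show that, for all $1\le m\le g$, the points of multiplicity at least $m$ on the theta divisors of $g$-dimensional principally polarized abelian varieties form a subvariety of codimension exactly $(m-1)g-\binom{m-1}{2}+1$ in the universal family. In particular the bound of Grushevsky and Salvati Manni for the codimension of $(\p^k\theta)_{\rm null}$ is always an equality, and their four conjectures on these loci hold. The proof uses degenerations of arbitrary torus rank.
\end{abstract}

\maketitle

\section{Introduction}
Let $\X_g\to\A_g$ be the universal family over the moduli space of complex principally polarized abelian varieties (ppavs) of dimension $g$. For a ppav $A$ with symmetric theta divisor $\T$ we put
$$
 \Sigma_m(A):=\{z\in A\mid {\rm mult}_z\T\ge m\}.
$$
As $A$ varies, these sets sweep out a closed subvariety $T_m=T_m^{(g)}$ of $\X_g$. Thus $T_1$ is the universal theta divisor, and by the heat equation $T_3$ is its singular locus $\T_{\rm sing}$. In the moduli space one has the loci
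$$
 F_{m,k}:=\{A\in\A_g\mid \dim\Sigma_m(A)\ge k\},\qquad G_k:=F_{3,k},
$$
the $F_{2,k}$ being those of Andreotti and Mayer \cite{am}. Inside $F_{k+2,0}$ lies the locus $(\p^k\theta)_{\rm null}$ of ppavs for which $\T$ has multiplicity $k+2,k+4,\dots$ at some two-torsion point. We refer to \cite{cm,gh} for surveys.

Koll\'ar \cite{ko} proved that $T_m$ is empty for $m>g$, and Smith and Varley \cite{sv} that $F_{g,0}$ consists of the products of elliptic curves. By work of Mumford and Debarre \cite{mu,deb}, the locus $T_2$ has codimension $g+1$. For larger $m$ there are many more equations than the codimension. Ciliberto and van der Geer \cite{cvdg} obtained $\codim G_k\ge k+3$. Grushevsky and Salvati Manni \cite[Theorem 6]{gsm} showed that $\tn^{(g-k)}\times\A_1^k$ is an irreducible component of $(\p^k\theta)_{\rm null}$, so that
\begin{equation}\label{gsmbound}
 \codim(\p^k\theta)_{\rm null}\le gk+1-\binom{k+1}{2}\qquad(1\le k\le g-2).
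\end{equation}
They conjectured that equality holds for $k=1,2$, that $\codim G_0=g$ and $\codim G_k\ge g+k$, and that $\T_{\rm sing}$ has codimension $2g$. They also proposed an induction on $g$, under the hypothesis that all components meet the boundary of torus rank one.

\smallskip
Here we compute the dimension of $T_m$ for all $g$ and $m$. Theorem \ref{main} states that
$$
 \codim_{\X_g}T_m=(m-1)g-\binom{m-1}{2}+1\qquad(1\le m\le g).
$$
Hence (\ref{gsmbound}) is an equality for every $k$, and remains one if the point is not required to be two-torsion. The conjectures above are the cases $m=3,4$; see Corollary \ref{cor}.

We also argue by induction with the Fourier--Jacobi expansion, as in \cite{mu,cvdg,gsm}, but we make no assumption on the torus rank $r$ of the degeneration. There are two main ingredients. The first is that the Satake boundary of a non-compact subvariety of $\A_g$ has codimension at most $g$ in it (Theorem \ref{bdry}). The second is a dimension count for the limit of $T_m$. This limit is governed by a Delaunay cell in $\Z^r$, as in \cite{an}, and reduction of the cell modulo two leaves only four cases. Compact families, which cannot be degenerated, are handled by a theorem of Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{gmst}. We also need a bound for $\dim\Sigma_m(A)$ on a single indecomposable ppav. For this we rely on the recent preprints of Meng and Popa \cite{mep} and of Huang and Jiang \cite{hj}, whose results are stated in Section \ref{indec}.

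\section{Notations}
We write $\ee(s):=\exp(2\pi i s)$. For $\tau$ in the Siegel space $\HH_g$, the theta divisor of $\C^g/(\tau\Z^g+\Z^g)$ is the zero set of
$$
 \vartheta(\tau,z):=\sum_{n\in\Z^g}\ee\left(\tfrac12\,{}^tn\tau n+{}^tnz\right).
$$
A change of symplectic basis translates this divisor by a two-torsion point, so $T_m$ is really defined over a level cover of $\A_g$. This does not affect dimensions. The dimension of a reducible variety is the maximal dimension of its components. We denote by $\A_g^*=\A_g\sqcup\A_{g-1}\sqcup\dots\sqcup\A_0$ the Satake compactification. For a closed subvariety $Y\subset\A_g$ we put $\p Y:=\overline Y\setminus Y$, with the closure taken in $\A_g^*$.

It is convenient to allow $m\le0$, when $\Sigma_m(A)=A$, and $g=0$, when $A$ is a point and $\vartheta=1$. By \cite[Theorem 17.13]{ko}, whenever $\Sigma_m(A)$ is non-empty we have
\begin{equation}\label{kollar}
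 \dim\Sigma_m(A)\le g-m.
\end{equation}
Stratifying by the dimension of the fibers gives
\begin{equation}\label{strat}
 \dim T_m=\max\{\dim F_{m,k}+k\mid k\ge0,\ F_{m,k}\ne\emptyset\}.
\end{equation}
Our goal is the following statement:
$$
 \dim T_m^{(g)}\le d(m,g):=g-1+\binom{g-m+2}{2}\quad\text{for all integers }m\le g.\eqno{(*_g)}
$$
The inequality is clear for $m\le1$, because $\dim T_1=d(1,g)$ and $\dim\X_g\le d(0,g)$. In particular $(*_0)$ and $(*_1)$ hold.

\section{The part of $T_m$ over the locus of decomposable ppavs}
A ppav is decomposable if it is a product of two ppavs of positive dimension. The theta function of a product is the product of the theta functions, so multiplicities add.

\begin{prop}\label{dec}
Let $2\le m\le g$.
\begin{enumerate}
\item[(i)] $\dim T_m\ge\dim F_{m,0}\ge\dim(\p^{m-2}\theta)_{\rm null}\ge d(m,g)$.
\item[(ii)] If $(*_h)$ holds for all $h<g$, the part of $T_m$ lying over decomposable ppavs has dimension at most $d(m,g)$.
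\end{enumerate}
\end{prop}
\begin{proof}
Put $n:=g-m+2$. Part (i) is the bound (\ref{gsmbound}): the locus $\tn^{(n)}\times\A_1^{m-2}$ maps finitely to $(\p^{m-2}\theta)_{\rm null}$, and has dimension $\binom{n+1}{2}+m-3=d(m,g)$.

Over $\A_{g_1}\times\A_{g_2}$ the locus $T_m$ is the union of the products $T_{m_1}^{(g_1)}\times T_{m_2}^{(g_2)}$ with $m_1+m_2=m$ and $0\le m_i\le g_i$. Part (ii) follows from the identity
$$
 d(m,g)-d(m_1,g_1)-d(m_2,g_2)=(g_1-m_1)(g_2-m_2).
$$
\end{proof}

\section{Points of high multiplicity on an indecomposable ppav}\label{indec}
In this section $A$ is indecomposable, so that $\T$ is irreducible, and $\T=-\T$. A subvariety of dimension $a$ has {\it minimal class} if its class is $[\T]^{g-a}/(g-a)!$. We use the following results.

\begin{enumerate}
\item[(a)] $\T$ is normal, so $\dim\Sing\T\le g-3$ \cite[Theorem 1]{el}.

\item[(b)] The Hodge ideal $\I=I_1(\T)$ is canonically attached to $\T\subset A$, and is trivial outside $\Sing\T$. It satisfies $H^i(A,\I(2\T)\otimes L)=0$ for all $i>0$ and $L\in{\rm Pic}^0(A)$. If $\T$ has multiplicity $\mu$ along a subvariety of codimension $c$, then $\I$ vanishes to order at least $\min(\mu-1,2\mu-c)$ at a general point of it \cite[Theorems E and 28.2]{mp}.

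\item[(c)] If an ideal sheaf $0\ne\I\ne{\mathcal O}_A$ has the vanishing property in (b), then it defines an integral, geometrically nondegenerate generic vanishing subscheme $X$ (\cite{mep}, \cite[Theorem 1.3]{hj}). Consequently $X':=\{y\mid X+y\subset\T\}$ is irreducible of dimension $g-1-\dim X$, and both $X$ and $X'$ have minimal class (\cite[Theorems 5.2 and 6.1]{pp}, \cite[Theorem 2]{sch}).

\item[(d)] If $\Sing\T$ has codimension three in $A$, then $A$ is a hyperelliptic Jacobian (\cite{mep} and \cite[Theorem 1.1]{hj}, building on \cite{chen}).
\end{enumerate}

We need the inequality of Proposition \ref{cliff}, which was proposed by Casalaina-Martin \cite[Question 4.7]{cm}. Meng and Popa \cite{mep} deduce it from the generic vanishing conjecture of \cite{pp}. We follow their deduction, which involves only symmetric subvarieties, and treat these by the next lemma. The first half of its proof is essentially due to Ran \cite{ran}; see also \cite{debmin}.

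\begin{lm}\label{symm}
Let $X,X'\subset A$ be irreducible subvarieties of minimal class and of positive dimensions $a,a'$, with $a+a'=g-1$. If $X+X'\subset\T$ and $X=-X$, then $\dim\Sing\T\ge g-3$.
\end{lm}
\begin{proof}
Choose linear coordinates orthonormal for the polarization. On a subvariety of minimal class the forms $dz_I$ of top degree are orthonormal for the $L^2$ product, normalized as usual. This applies to $X$, $X'$ and $\T$. Since $h^0(\omega_\T)=g$, the forms $dz_K$ with $|K|=g-1$ are a basis of the holomorphic top forms on a resolution of $\T$. Let $\sigma:X\times X'\to\T$ be the sum map. Expanding $\sigma^*dz_K$ we find, for $|I|=a$ and $|J|=a'$,
$$
 \langle p_1^*dz_I\wedge p_2^*dz_J,\ \sigma^*dz_K\rangle_{X\times X'}
 =\langle dz_I\wedge dz_J,\ dz_K\rangle_\T.
$$
Thus $\sigma^*dz_K\ne0$, and $\sigma$ is generically finite, say of degree $N$. The trace is adjoint to $\sigma^*$, and $p_1^*dz_I\wedge p_2^*dz_J=p_1^*dz_I\wedge\sigma^*dz_J$, so
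\begin{equation}\label{trace}
 {\rm Tr}_\sigma(p_1^*dz_I)\wedge dz_J=dz_I\wedge dz_J\quad\text{on }\T.
\end{equation}

Near a general point $z\in\T$ let $(x_i(z),y_i(z))$, $1\le i\le N$, be the local inverses of $\sigma$. The space $U:=T_z\T$ is the direct sum of $U_i:=T_{x_i}X$ and $U_i':=T_{y_i}X'$, and $dx_i$ is the projection $\Pi_i$ onto $U_i$. By (\ref{trace}), $\sum_i\wedge^a\Pi_i$ is the identity of $\wedge^aU$. Each summand is an idempotent $u_i\otimes\varphi_i$ of rank one, where $u_i$ spans $\wedge^aU_i$. Taking traces gives $N=\dim\wedge^aU$. Hence the $u_i$ form a basis, and the $\varphi_i$ form the dual basis. In particular $\varphi_1(u_j)=0$ for $j\ne1$, which means that $U_j\cap U_1'\ne0$.

Some $u_j$ has a non-zero component in the summand $\wedge^{a-1}U_1\otimes U_1'$ of $\wedge^aU$. Then $j\ne1$, and $u_j$ is not divisible by an element of $\wedge^2U_1'$. Therefore $U_j\cap U_1'$ is a line.

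The Gauss map of $\T$ is generically finite, so the Hessian of $\vartheta$ is nondegenerate on $U$. Differentiating $\vartheta(x+y)=0$ along $X$ and along $X'$ shows that $U_i'=U_i^\perp$ for this form. So $U_1\cap U_j'=(U_1'+U_j)^\perp$ is also a line. Now consider
$$
 w(z):=x_1-y_j=x_j-y_1.
$$
This point lies in $X-X'=-(X+X')=\T$. The kernel of $dw=\Pi_1+\Pi_j-1$ is $(U_1\cap U_j')\oplus(U_j\cap U_1')$, so $w$ has constant rank $g-3$ near the general point $z$.

Suppose that $w$ takes a value in the smooth locus of $\T$, and hence does so on an open set. There the tangent space of $\T$ at $w(z)$ contains $U_1$ and $U_1'$, because $X-y_j$ and $x_j-X'$ lie in $\T$. It is thus equal to $T_z\T$. The Gauss map then factors locally through $w$, which is impossible because it has rank $g-1$. Hence the image of $w$ lies in $\Sing\T$.
\end{proof}

\begin{prop}\label{cliff}
If $A$ is indecomposable, $m\ge2$ and $\Sigma_m(A)\ne\emptyset$, then $\dim\Sigma_m(A)\le g-2m+1$.
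\end{prop}
\begin{proof}
For $m=2$ this is (a). Suppose that $m\ge3$ and that a component of $\Sigma_m(A)$ has codimension at most $2m-2$. By (b), the ideal $I_1(\T)$ vanishes to order at least two at some point. Its zero scheme $X$ is symmetric, and it is integral by (c). So $X$ is not a point, and $1\le\dim X\le g-3$. By (c), Lemma \ref{symm} and (d), $A$ is a Jacobian. For a Jacobian $\Sigma_m(A)$ is a translate of $W^{m-1}_{g-1}$, which has codimension at least $2m-1$ by the theorems of Clifford and Martens \cite{acgh}. This is a contradiction.
\end{proof}

\section{The boundary of a subvariety of $\A_g$}
By \cite[Theorem B]{gmst}, every compact subvariety $Y\subset\A_g$ satisfies
\begin{equation}\label{compact}
 \dim Y\le\max(g-1,\ g^2/16).
\end{equation}
For non-compact subvarieties we prove the following.

\begin{thm}\label{bdry}
If $Y\subset\A_g$ is an irreducible closed subvariety and $\p Y\ne\emptyset$, then $\dim Y\le\dim\p Y+g$.
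\end{thm}
\begin{proof}
Embed $\A_g^*$ in a projective space and choose $y_0\in\p Y$. We cut $\overline Y$ by $\dim\p Y$ general hyperplanes through $y_0$, and take a component through $y_0$. This reduces us to the case when $\p Y$ is finite. Suppose then that $\dim Y>g$.

Let $u_i$ be affine coordinates centered at $y_0$, and let $\rho:=\sum|u_i|^2$. For small $\delta>0$ the compact set $K:=\overline Y\cap\{\rho\le\delta\}$ meets $\p Y$ only in $y_0$. The polarization gives a period $\lambda\in\tau\Z^g+\Z^g$ the length $({}^t\lambda(\im\tau)^{-1}\bar\lambda)^{1/2}$. Let $\sys(A)$ be the minimal length of a non-zero period of $A$. This is a positive continuous function on $\A_g$, and by reduction theory it tends to zero at the boundary. We can therefore choose a value $\epsilon$ of $\sys$ on $K\setminus\{y_0\}$ which is smaller than all its values on $K\cap\{\rho=\delta\}$.

Let $M\subset K\setminus\{y_0\}$ be the set of ppavs having a primitive period of length exactly $\epsilon$. It is non-empty. It is closed in $K\setminus\{y_0\}$, since locally on $\HH_g$ only finitely many periods have bounded length. So $\rho$ attains its maximum on $M$ at some $A_0$, and $\rho(A_0)<\delta$ by the choice of $\epsilon$.

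Choose a period matrix $\tau_0$ of $A_0$ for which the period of length $\epsilon$ is the first basis vector $e_1$ of $\Z^g$. Put $v:=(\im\tau_0)^{-1}e_1\in\R^g$ and
$$
 {\mathcal L}:=\{\tau\in\HH_g\mid\tau v=\tau_0v\}.
$$
On ${\mathcal L}$ we have $(\im\tau)^{-1}e_1=v$, so the length of $e_1$ is constant. Since ${\mathcal L}$ is defined by $g$ holomorphic equations, its intersection with the preimage of $Y$ contains a germ of a curve through $\tau_0$. This germ maps into $M$, so on it $\sum|u_i|^2$ has a maximum at $\tau_0$. By the maximum principle all the $u_i$ are constant on the germ. This is impossible, because $\HH_g\to\A_g$ has discrete fibers.
\end{proof}

\begin{rem}
The bound is attained by $\A_g$ and by Hilbert modular varieties. For Hodge generic $Y$ it also follows from \cite[Theorem A]{gmst}. The slices ${\mathcal L}$ are real analogues of the Hecke translates of $\{E\}\times\A_{g-1}$ used there.
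\end{rem}

\section{Equations for the limits of $T_m$}
We fix $m\ge2$ and $g=h+r$ with $r\ge1$, and write
$$
 \tau=\begin{pmatrix}\tau'&b\\ {}^tb&\omega\end{pmatrix},\quad
 z=\begin{pmatrix}z'\\ z''\end{pmatrix},\qquad\tau'\in\HH_h,\ z'\in\C^h.
$$
The Fourier--Jacobi expansion of the theta function is
$$
 \vartheta(\tau,z)=\sum_{\nu\in\Z^r}c(\nu)\,\vartheta(\tau',x(\nu)),
$$
where
$$
 x(\nu):=z'+b\nu,\qquad c(\nu):=\ee\left(\tfrac12\,{}^t\nu\omega\nu+{}^t\nu z''\right).
$$
Here $x$ belongs to the vector space $\VV$ of affine maps $\Z^r\to\C^h$. The function $c$ belongs to the group $\TT$ of functions $\ee(q):\Z^r\to\C^*$, with $q$ a complex polynomial of degree at most two. We take these functions modulo constant factors, or normalize them by $c(0)=1$.

The group $\TT$ is an algebraic torus. Its one-parameter subgroups are $t^f:\nu\mapsto t^{f(\nu)}$, where $f$ runs over the lattice ${\mathcal Q}$ of integer-valued polynomials on $\Z^r$ of degree at most two with $f(0)=0$. We call $f$ {\it positive} if its quadratic part is positive definite.

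The map $(\tau,z)\mapsto(\tau',x,c)$ is a covering of an open subset $\Omega$ of $\HH_h\times\VV\times\TT$. Differentiation in $z''$ multiplies $c(\nu)$ by polynomials in $\nu$. So on $\Omega$ the locus $T_m$ is defined by
\begin{equation}\label{eqs}
 \sum_{\nu\in\Z^r}p(\nu)\,c(\nu)\,\p^\alpha\vartheta(\tau',x(\nu))=0\qquad(\deg p+|\alpha|<m),
\end{equation}
where $p$ is a non-zero complex polynomial and $\p^\alpha$ is a partial derivative on $\C^h$.

For a positive $f$, let $M_f(p)$ be the finite set on which $f$ attains its minimum on $\{\nu\in\Z^r\mid p(\nu)\ne0\}$. Note that
\begin{equation}\label{prod}
 M_f(pq)=M_f(p)\cap\{q\ne0\}\quad\text{if the right side is non-empty.}
\end{equation}
We keep only the leading terms of (\ref{eqs}):
\begin{equation}\label{init}
 \sum_{\nu\in M_f(p)}p(\nu)\,c(\nu)\,\p^\alpha\vartheta(\tau',x(\nu))=0\qquad(\deg p+|\alpha|<m).
\end{equation}

Now fix $\tau'$, and let $B$ be the corresponding ppav. Pairs of affine maps $u,u':\Z^r\to\Z^h$ act on $\VV\times\TT$ by
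\begin{equation}\label{action}
 (x,c)\mapsto\left(x+\tau'u+u',\ c\cdot\ee(\tfrac12\,{}^tu\tau'u+{}^tux)\right).
\end{equation}
The quotient ${\mathcal T}$ is a principal $\TT$-bundle over $B^{r+1}$, and so an algebraic variety. Up to a common factor, the action replaces $c(\nu)\p^\alpha\vartheta$ by $c(\nu)(\p-2\pi iu(\nu))^\alpha\vartheta$. By (\ref{prod}) it therefore preserves the system (\ref{init}), which thus defines a subset
$$
 S_f\subset{\mathcal T}.
$$
The equations are Laurent polynomials along the fibers. Hence the closure of $S_f$ in a fiberwise projective compactification of ${\mathcal T}$ is analytic, and $S_f$ is algebraic by Chow's theorem. Directly from (\ref{init}) we see that
\begin{equation}\label{isol}
 \text{if $\deg p\le j$ and $M_f(p)=\{\nu\}$, then $x(\nu)\in\Sigma_{m-j}(B)$ on $S_f$.}
\end{equation}

\begin{prop}\label{limit}
Let $Z$ be an irreducible component of $T_m$, let $Y\subset\A_g$ be its image, and let $B\in\p Y\cap\A_h$. Then for a suitable period matrix of $B$ and some positive $f$, the set $S_f$ is non-empty and
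$$
 \dim S_f\ge\dim Z-\dim\p Y.
$$
\end{prop}
\begin{proof}
Let $\widetilde Z\subset\Omega$ be the union of those irreducible components of the zero set of (\ref{eqs}) which lie over $Y$ and have dimension $\dim Z$.

Choose an algebraic curve in $Z$ with a puncture at which its image in $\A_g^*$ tends to $B$, and let $t$ be a local coordinate there. We use the standard description of one-parameter degenerations, see \cite{fc}. After a finite base change and a change of symplectic basis, the period matrix is
$$
 \tau(t)=\tau_0(t)+\frac{\log t}{2\pi i}\begin{pmatrix}0&0\\0&Q\end{pmatrix}.
$$
Here $Q$ is a positive definite integral $r\times r$ matrix, $\tau_0$ is holomorphic at $t=0$, and $\tau'(0)$ is a period matrix of $B$. The point of multiplicity at least $m$ is an algebraic section, so a multiple of it extends to the identity component of the N\'eron model. Thus $z(t)=z_0(t)+\tau(t)\gamma$, with $z_0$ holomorphic at $0$ and $\gamma\in\Q^g$. After a further base change we obtain an arc $t\mapsto t^f\xi(t)$ in $\widetilde Z$. Here $f\in{\mathcal Q}$ is positive, and $\xi$ is a holomorphic map from a disc $\Delta$ to $\HH_h\times\VV\times\TT$.

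Let $U$ be a small neighborhood of $\xi(0)$. After shrinking $\Delta$, the formula $(t,\xi)\mapsto t^f\xi$ defines a submersion $\phi:\Delta^*\times U\to\Omega$. The pullback of each equation (\ref{eqs}) is a Laurent series in $t$, whose exponents are the values of $f$ on $\{p\ne0\}$. Dividing by the lowest of these powers of $t$, we get a holomorphic function on $\Delta\times U$ which restricts to (\ref{init}) at $t=0$. Let ${\mathcal N}$ be the common zero set of these functions.

The set $\phi^{-1}(\widetilde Z)$ is a union of irreducible components of ${\mathcal N}\setminus\{t=0\}$, of dimension $\dim Z+1$. One of them contains the arc $(t,\xi(t))$. Its closure is a component of ${\mathcal N}$, and meets $\{t=0\}$ in an analytic set $Z_0$ of pure dimension $\dim Z$ passing through $\xi(0)$.

For every $(\tau',x,c)\in Z_0$, the class of $\tau'$ in $\A_g^*$ is a limit of points of $Y$, and so lies in $\p Y$. Hence the fiber of $Z_0\to\HH_h$ through $\xi(0)$ has dimension at least $\dim Z-\dim\p Y$. This fiber satisfies (\ref{init}).
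\end{proof}

We now improve the choice of $f$ by taking further initial degenerations, in the manner of tropical geometry. The dimension of a finite subset of $\Z^r$ will mean that of its affine span. For a positive $f$ we put
$$
 P:=M_f(1).
$$
If $P$ spans a hyperplane $\{\ell=0\}$, we put $P':=M_f(\ell)$; otherwise $P':=\emptyset$. Let $W$ be the space of complex polynomials of degree at most two which vanish on $P$ and are constant on $P'$.

\begin{prop}\label{fibers}
Let $s\ge0$. Among the positive $f$ with $\dim S_f\ge s$, choose one for which $(\#P,\#P')$ is lexicographically minimal. Let $S$ be an irreducible component of $S_f$ of dimension at least $s$.
\begin{enumerate}
\item[(i)] If $\dim P=r$ and $\nu_0\in P$, the fibers of $x(\nu_0):S\to B$ have dimension at most $\dim W$.
\item[(ii)] If $\dim P=r-1$, $\nu_0\in P$ and $\nu_1\in P'$, the fibers of $(x(\nu_0),x(\nu_1)):S\to B\times B$ have dimension at most $\dim W$.
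\end{enumerate}
\end{prop}
\begin{proof}
Let $C$ be the normalization of an irreducible algebraic curve in $S$. Since $B^{r+1}$ is compact, near a puncture of $C$ the map to ${\mathcal T}$ has the form $t\mapsto t^{f'}\xi(t)$, with $f'\in{\mathcal Q}$ and $\xi$ holomorphic at $0$. We claim that $f'$ is constant on $P$ and constant on $P'$.

Consider the closure in $\C\times{\mathcal T}$ of $\{(t,\xi)\mid t\ne0,\ t^{f'}\xi\in S\}$. Its fiber over $t=0$ contains $\xi(0)$, and so has dimension $\dim S$. This fiber satisfies the equations (\ref{init}) with each $M_f(p)$ replaced by the subset on which $f'$ is minimal.

For $N\gg0$ that subset is $M_{Nf+f'}(p)$, for all $p$ of degree less than $m$ at once. Indeed, no such $p$ vanishes on all of $\{0,\dots,m\}^r$, so all the $M_f(p)$ lie in one finite sublevel set of $f$. For $N\gg0$ the function $Nf+f'$ is positive, orders this set lexicographically by $(f,f')$, and takes larger values outside it. Thus $\dim S_{Nf+f'}\ge s$. The minimality of $\#P$ shows that $f'$ is constant on $P$, and then the minimality of $\#P'$ shows that it is constant on $P'$. This proves the claim.

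Now let the curve lie in a fiber of the map in (i) or (ii). Put
$$
 \psi_\nu:=\log|c(\nu)|+\pi\,{}^t(\im x(\nu))(\im\tau')^{-1}(\im x(\nu)).
$$
The differences of these functions are invariant under (\ref{action}), so they are defined on ${\mathcal T}$. Let $\nu\in P$. Since $x(\nu_0)$ is constant, $\psi_\nu-\psi_{\nu_0}$ is subharmonic on $C$. Near a puncture it equals $(f'(\nu)-f'(\nu_0))\log|t|+O(1)$, which is bounded by the claim. It is therefore constant. The vanishing of its Laplacian shows that $x(\nu)$ is constant on any local lift of $C$ to $\VV\times\TT$, and then so is $c(\nu)/c(\nu_0)$. In case (ii) the same holds for $\nu\in P'$, with $\nu_1$ in place of $\nu_0$.

In both cases $P\cup P'$ has dimension $r$, so the affine map $x$ is constant. Thus $C$ maps to one orbit of the group of those $c\in\TT$ which are constant on $P$ and constant on $P'$. The Lie algebra of this group is isomorphic to $W$. Any two points of an irreducible variety lie on an irreducible curve, so each component of the fiber lies in one orbit.
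\end{proof}

To apply (\ref{isol}) we need polynomials of low degree that single out a point of $P$. We say that a finite set is {\it $j$-separated} if every function on it is the restriction of a polynomial of degree at most $j$. The first assertion below is the classical parity argument of Voronoi.

\begin{lm}\label{parity}
Let $P$ be the set of minima on $\Z^r$ of a positive definite quadratic function. Then $P$ maps bijectively onto its image $\bar P\subset\F_2^r$. Moreover:
\begin{enumerate}
\item[(i)] $P$ is $(\dim P)$-separated;
\item[(ii)] if $\bar P\ne\F_2^r$, then $P$ is $(r-1)$-separated;
\item[(iii)] if $\bar P$ contains no affine hyperplane, then $P$ is $(r-2)$-separated;
\item[(iv)] if $\bar P$ contains an affine subspace of dimension $a$, then $\dim P\ge a$, and $P$ imposes at least $1+\binom{a+1}{2}$ conditions on polynomials of degree at most two.
\end{enumerate}
\end{lm}
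\begin{proof}
If two points of $P$ were congruent modulo two, their midpoint would be a lattice point with a smaller value.

Consider the integer matrix of the values on $P$ of the monomials of degree at most $j$. Its rank is at least the rank of its reduction modulo two. Taking $j=1,2$ gives (iv).

If $P$ is not $j$-separated, it follows that some non-zero function $\F_2^r\to\F_2$ supported on $\bar P$ is orthogonal to all polynomials of degree at most $j$. Such a function has degree at most $r-1-j$. (This is Reed--Muller duality: a polynomial of degree less than $r$ sums to zero over $\F_2^r$, and the two spaces have complementary dimensions.) For $j=r$ there is no such function. For $j=r-1$ it is the constant $1$. For $j=r-2$ it is affine, so its support contains a hyperplane. This proves (ii) and (iii). For (i) we apply the case $j=r$ to the lattice of integer points in the affine span of $P$.
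\end{proof}

\section{Codimensions of $T_m$, $(\p^k\theta)_{\rm null}$, and $G_k$}

\begin{thm}\label{main}
For all $1\le m\le g$ we have $\dim T_m=g-1+\binom{g-m+2}{2}$. Equivalently,
$$
 \codim_{\X_g}T_m=(m-1)g-\binom{m-1}{2}+1.
$$
\end{thm}
\begin{proof}
We may assume $m\ge2$. By Proposition \ref{dec}(i) it is enough to prove $(*_g)$, which we do by induction on $g$. Put
$$
 n:=g-m+2,\qquad d:=d(m,g)=g-1+\binom n2.
$$
Let $Z$ be an irreducible component of $T_m$, let $Y\subset\A_g$ be its image, and let $k:=\dim Z-\dim Y$. By Proposition \ref{dec}(ii) we may assume that a general point of $Y$ is indecomposable. Proposition \ref{cliff} then gives $0\le k\le g-2m+1$, that is,
\begin{equation}\label{gk}
 g\le g+k\le2n-3.
\end{equation}

Suppose first that $Y$ is compact. By (\ref{gk}) we have $\binom{n-1}{2}\ge(g^2-1)/8\ge g^2/16$, and $k\le n-2$ by (\ref{kollar}). So (\ref{compact}) gives
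$$
 \dim Z\le g-1+\binom{n-1}{2}+n-2<d.
$$

Now suppose that $Y$ is not compact, and put $y:=\dim\p Y$. Let $B$ be a general point of a $y$-dimensional component of $\p Y$, say $B\in\A_h$ with $h=g-r$. By (\ref{strat}) and $(*_h)$, we have $y+\dim\Sigma_a(B)\le d(a,h)$ whenever $\Sigma_a(B)\ne\emptyset$. Thus each of the following holds, provided the set in it is non-empty:
\begin{align}
 y+\dim\Sigma_{m-r}(B)&\le d-r,\label{i0}\\
 y+\dim\Sigma_{m-r+1}(B)&\le d-r-(n-1),\label{i1}\\
 y+\dim\Sigma_{m-r+2}(B)&\le d-r-(2n-3).\label{i2}
\end{align}

We have two bounds for $\dim Z$. Theorem \ref{bdry} and (\ref{gk}) give
\begin{equation}\label{first}
 \dim Z\le y+2n-3.
\end{equation}
By Proposition \ref{limit} we can choose $f$ and $S$ as in Proposition \ref{fibers}, with $s=\dim Z-y$. Then $S\ne\emptyset$ and
\begin{equation}\label{second}
 \dim Z\le y+\dim S.
\end{equation}
Fix $\nu_0\in P$. If $P$ is $j$-separated, then by (\ref{prod}) and (\ref{isol}) the map $x(\nu_0)$ sends $S$ into $\Sigma_{m-j}(B)$. We distinguish four cases, using Lemma \ref{parity} in each.

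\smallskip\noindent{\it Case 1: $\bar P$ contains no affine hyperplane.}
Then $P$ is $(r-2)$-separated, so $\Sigma_{m-r+2}(B)\ne\emptyset$. By (\ref{first}) and (\ref{i2}) we get $\dim Z\le d-r$.

\smallskip\noindent{\it Case 2: $\bar P=\F_2^r$.}
Then $\dim P=r$, the set $P$ is $r$-separated, and
$$
 \dim W\le\binom{r+2}{2}-1-\binom{r+1}{2}=r.
$$
Proposition \ref{fibers}(i) gives $\dim S\le\dim\Sigma_{m-r}(B)+r$. By (\ref{second}) and (\ref{i0}) we get $\dim Z\le d$.

\smallskip
In the remaining cases $\bar P$ contains a hyperplane and is not all of $\F_2^r$. Then $\dim P\ge r-1$, and $P$ is $(r-1)$-separated, so (\ref{i1}) applies. The space $W_0$ of polynomials of degree at most two vanishing on $P$ satisfies
$$
 \dim W_0\le\binom{r+2}{2}-1-\binom r2=2r.
$$

\smallskip\noindent{\it Case 3: $\dim P=r$.}
Here $W=W_0$. Proposition \ref{fibers}(i), (\ref{second}) and (\ref{i1}) give $\dim Z\le d+r-n+1$. On the other hand (\ref{first}) and (\ref{i1}) give $\dim Z\le d-r+n-2$. Adding the two inequalities we get $\dim Z<d$.

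\smallskip\noindent{\it Case 4: $\dim P=r-1$.}
Choose the equation $\ell$ of the span of $P$ so that $\ell(\Z^r)=\Z$. Then $\bar P$ is exactly the hyperplane $\ell\equiv0$ modulo two. Put $e:=\dim P'$.

The space $W_0$ contains the products of $\ell$ with all affine functions. As $\ell$ has no zero on $P'$, the restrictions of these products to $P'$ span a space of dimension $e+1$. Being constant on $P'$ therefore imposes at least $e$ conditions on $W_0$, and
$$
 \dim W\le2r-e.
$$

Next we show that $\ell$ is odd on $P'$. Otherwise some $\nu\in P'$ is congruent modulo two to some $\nu'\in P$. Their midpoint is a lattice point at which $\ell\ne0$, and at which $f$ is smaller than $(f(\nu)+f(\nu'))/2\le f(\nu)$. This contradicts the definition of $P'$.

So $P'$ is the set of minima of $f$ on the affine lattice $\{\ell\text{ odd}\}$. By Lemma \ref{parity}(i), applied to that lattice, $P'$ is $e$-separated. Fix $\nu_1\in P'$, and a polynomial $p$ of degree at most $e$ which vanishes on $P'\setminus\{\nu_1\}$ but not at $\nu_1$. Then $M_f(\ell p)=\{\nu_1\}$, so $x(\nu_1)$ sends $S$ into $\Sigma_{m-e-1}(B)$. By (\ref{kollar}) this set has dimension at most $h-m+e+1=n-r+e-1$. Proposition \ref{fibers}(ii), (\ref{second}) and (\ref{i1}) now give
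$$
 \dim Z\le(d-r-n+1)+(n-r+e-1)+(2r-e)=d.
$$
This completes the induction.
\end{proof}

\begin{cor}\label{cor}\
\begin{enumerate}
\item[(i)] For all $0\le k\le g-2$,
$$
 \codim_{\A_g}(\p^k\theta)_{\rm null}=\codim_{\A_g}F_{k+2,0}=gk+1-\binom{k+1}{2}.
$$
\item[(ii)] For all $2\le m\le g$ and $0\le k\le g-m$,
$$
 \codim_{\A_g}F_{m,k}\ge(m-2)g-\binom{m-1}{2}+1+k,
$$
with equality for $k=0$ and for $k=g-m$.
\item[(iii)] Conjectures 1--4 of \cite{gsm} hold. Namely, for $g\ge3$ the locus $(\p\theta)_{\rm null}$ has pure codimension $g$, and
$$
 \codim_{\X_g}\T_{\rm sing}=2g,\quad\codim_{\A_g}G_0=g,\quad\codim_{\A_g}G_k\ge g+k.
$$
For $g\ge4$ we have $\codim_{\A_g}(\p^2\theta)_{\rm null}=2g-2$.
\end{enumerate}
\end{cor}
\begin{proof}
By the theorem, all the inequalities in Proposition \ref{dec}(i) are equalities, which gives (i). The inequality in (ii) follows from (\ref{strat}). It is an equality for $k=0$ by (i). It is one for $k=g-m$ because $F_{m,g-m}$ contains the image of $\A_{g-m+1}\times\A_1^{m-1}$, which has dimension $d(m,g)-(g-m)$.

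Part (iii) consists of the cases $m=3,4$. Purity holds because $(\p\theta)_{\rm null}$ is locally a union of zero sets of gradients of odd theta functions, each given by $g$ equations.
\end{proof}

\begin{rem}
Since $d(m,g)=d(m-1,g-1)+1$, the product of $\A_1$ with a component of $T_{m-1}^{(g-1)}$ of maximal dimension is a component of $T_m^{(g)}$ of maximal dimension. For $m\ge3$ such components thus arise from the universal theta divisor in dimension $g-m+1$, from $T_2^{(g-m+2)}$, and from $(\p\theta)_{\rm null}^{(g-m+3)}$. We do not classify the components of maximal dimension. In particular we do not know whether, for $m\ge4$, all of them lie over the decomposable locus. The proof shows that any other one would have to fall under Case 2 or Case 4.
\end{rem}

\begin{thebibliography}{99}

\bibitem{an} V.~Alexeev and I.~Nakamura, {\it On Mumford's construction of degenerating abelian varieties}, Tohoku Math. J. {\bf 51} (1999).

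\bibitem{am} A.~Andreotti and A.~Mayer, {\it On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa {\bf 21} (1967).

\bibitem{acgh} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, {\it Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem{cm} S.~Casalaina-Martin, {\it Singularities of theta divisors in algebraic geometry}, arXiv:1207.1042.

\bibitem{chen} Y.~Chen, {\it Generic vanishing subschemes of codimension three}, arXiv:2609.15391.

\bibitem{cvdg} C.~Ciliberto and G.~van der Geer, {\it Andreotti--Mayer loci and the Schottky problem}, Doc. Math. {\bf 13} (2008).

\bibitem{deb} O.~Debarre, {\it Le lieu des vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier a deux composantes}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992).

\bibitem{debmin} O.~Debarre, {\it Minimal cohomology classes and Jacobians}, J. Algebraic Geom. {\bf 4} (1995).

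\bibitem{el} L.~Ein and R.~Lazarsfeld, {\it Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. {\bf 10} (1997).

\bibitem{fc} G.~Faltings and C.-L.~Chai, {\it Degeneration of abelian varieties}, Springer, 1990.

\bibitem{gh} S.~Grushevsky and K.~Hulek, {\it Geometry of theta divisors --- a survey}, arXiv:1204.2734.

\bibitem{gmst} S.~Grushevsky, G.~Mondello, R.~Salvati Manni and J.~Tsimerman, {\it Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem{gsm} S.~Grushevsky and R.~Salvati Manni, {\it The loci of abelian varieties with points of high multiplicity on the theta divisor}, arXiv:0805.4148.

\bibitem{hj} S.~Huang and Z.~Jiang, {\it GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.

\bibitem{ko} J.~Koll\'ar, {\it Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

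\bibitem{mep} F.~Meng and M.~Popa, {\it Generic vanishing and singularities of theta divisors}, arXiv:2611.24361.

\bibitem{mu} D.~Mumford, {\it On the Kodaira dimension of the Siegel modular variety}, in Lecture Notes in Math. {\bf 997}, Springer, 1983.

\bibitem{mp} M.~Musta\c t\u a and M.~Popa, {\it Hodge ideals}, Mem. Amer. Math. Soc. {\bf 262} (2019).

\bibitem{pp} G.~Pareschi and M.~Popa, {\it Generic vanishing and minimal cohomology classes on abelian varieties}, Math. Ann. {\bf 340} (2008).

\bibitem{ran} Z.~Ran, {\it On subvarieties of abelian varieties}, Invent. Math. {\bf 62} (1981).

\bibitem{sch} S.~Schreieder, {\it Decomposable theta divisors and generic vanishing}, Int. Math. Res. Not. (2017).

\bibitem{sv} R.~Smith and R.~Varley, {\it Multiplicity $g$ points on theta divisors}, Duke Math. J. {\bf 82} (1996).

\end{thebibliography}
\end{document}
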